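\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dM}{\dim_{\textup{Min}}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}

\begin{document}
\title[Generic singular sets have Minkowski dimension below $n-10$]{Singular sets of generic area minimizing hypersurfaces have Minkowski dimension below $n-10$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth closed oriented $(n-1)$-dimensional submanifold of $\R^{n+1}$ has arbitrarily small perturbations for which the singular set of each minimizing current has upper Minkowski dimension at most $n-10-\epsilon_*$, where $\epsilon_*>0$ is an absolute constant. This lowers the Minkowski bound of Li by more than one half for every $n$ and to below the next integer, and it strengthens the Hausdorff bound of Chodosh--Mantoulidis--Schulze--Wang. The main new tool is a Liouville theorem for minimizers that are allowed to cross a quadratic cylinder.
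\end{abstract}
\maketitle

\section{Introduction}

A smooth closed oriented submanifold $\Gamma^{n-1}\subset\R^{n+1}$ always bounds an integral current of least area. Such a minimizing current is a smooth hypersurface outside a closed set of Hausdorff dimension at most $n-7$ \cite{Fed}. The same bound holds for the Minkowski dimension \cite{CN,NV}, and the Simons cone shows that it is sharp \cite{BDGG}.

It is conjectured that the singularities disappear after a generic perturbation of $\Gamma$. This was proved in $\R^8$ by Hardt--Simon \cite{HS}, and in $\R^9$ and $\R^{10}$ by Chodosh--Mantoulidis--Schulze \cite{CMSa}. In \cite{CMSb} the latter authors bounded the Hausdorff dimension of the generic singular set by $n-8-\kappa_n$, where
\[
\kappa_m=\frac{m-2}{2}-\sqrt{\frac{(m-2)^2}{4}-(m-1)}\in(1,2],\qquad m\geqslant7 .
\]
Li \cite{Li} obtained this bound for the Minkowski dimension. Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW} then proved the conjecture in $\R^{11}$ and lowered the Hausdorff bound to $n-10-\epsilon_n$ for some $\epsilon_n>0$. To our knowledge, Li's bound has remained the best one for the Minkowski dimension. We prove the following.

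\begin{thm}\label{main}
Let $\Gamma^{n-1}\subset\R^{n+1}$ be a smooth closed oriented submanifold. There are arbitrarily $C^\infty$-small perturbations $\Gamma'$ of $\Gamma$ such that every minimizing integral $n$-current with boundary $[\![\Gamma']\!]$ equals $[\![M']\!]$ for a smooth precompact oriented hypersurface $M'$ with $\partial M'=\Gamma'$, and
\[
\sing M'=\emptyset\ \text{ if }n+1\leqslant11,\qquad \dM\sing M'\leqslant n-10-\epsilon_*\ \text{ if }n+1\geqslant12 .
\]
Here $\epsilon_*=\min\{3/7,\mathfrak g\}>0$ does not depend on $n$. Moreover the quantitative strata satisfy
\[
\dM\mathcal S^l_\omega(M')\leqslant l-1-\kappa_{n-l}\qquad\text{for }l\leqslant n-8\text{ and }\omega>0,
\]
where a negative bound means that the set is empty.
\end{thm}

The constant $\mathfrak g$ is the gap found in \cite{CMSW}. The first eigenvalue of $-\Delta-|A|^2$ on the link of a nonflat minimizing cone in $\R^8$ can be written as $-\kappa(5-\kappa)$ with $2\leqslant\kappa\leqslant5/2$. Then $\mathfrak g\in(0,\infty]$ is the infimum of $\kappa-2$ over the cones that are not quadratic. No such cone is known.

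The constant of \cite[Theorem 1.4]{CMSW} is at most the minimum of $\mathfrak g$ and the gap above $1$ in the homogeneities of Jacobi fields on quadratic cylinders. For the cone over $S^2\times S^4$ that gap is $(\sqrt{61}-7)/2<0.406<3/7$. Thus Theorem \ref{main} contains their Hausdorff bound for the Plateau problem, and has a better constant whenever $\mathfrak g\geqslant0.406$. The bound on the strata improves the bound $l-1-\kappa_n$ of \cite{Li} for $l\geqslant3$.

Theorem \ref{main} follows from a local statement about families.

\begin{thm}\label{family}
Let $n\geqslant 7$, let $I\subset\R$ be any set, and let $(T_t)_{t\in I}$ be minimizing boundaries in $B_2\subset\R^{n+1}$ with $\dist(T_s,T_t)\geqslant|s-t|$. Then for all $t\in I$ outside a Lebesgue null set,
\[
\dM(B_1\cap\sing T_t)\leqslant n-10-\epsilon_*,\qquad \dM(B_1\cap \mathcal S^l_\omega(T_t))\leqslant l-1-\kappa_{n-l}
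\]
for all $l\leqslant n-8$ and $\omega>0$.
\end{thm}

As in \cite{CMSW}, the critical case is a cylinder $\bC$ over a quadratic cone in $\R^8$, and we use their idea of a second blow-up to Jacobi fields on $\bC$. For Hausdorff dimension one may sort the singular points into countably many classes by their behavior at infinitely small scales. This is not allowed for Minkowski dimension. We must also count points where the hypersurface resembles $\bC$ over a long but finite range of scales and then turns into something else. Stationary examples of such behavior were constructed by Halavati--Spolaor \cite{HaSp}.

The fastest ways of leaving $\bC$ would destroy the gain in our count. The next theorem shows that they produce no singularities. In it, $h$ is the function, homogeneous of degree three, whose level sets are the Hardt--Simon leaves of $\bC$.

\begin{thm}\label{liouville}
Let $M$ be a minimizing boundary in $\R^{n+1}$ on which $|h(z)|\leqslant K(1+|z|)^{11/10}$ for some $K$. Then $M=\bC$ or $M$ is smooth.
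\end{thm}

The Liouville theorem of Edelen--Sz\'ekelyhidi \cite{ES}, which extends one of Simon \cite{SimL}, concerns hypersurfaces on one side of $\bC$. Here $M$ may cross $\bC$, as the Bombieri--De Giorgi--Giusti graph does. We measure distance to $\bC$ by the leaves, as in \cite{Sze,ES}, and use the sliding method in the spirit of \cite{BHM}. The remaining ways of leaving $\bC$ confine the singular points to a quadric in the spine. A weighted covering argument, which builds on \cite{CN,FROS,Li}, balances this gain against the growth of the distance to $\bC$.

\begin{rmk}
We do not prove the conjecture, even in $\R^{12}$, where our bound is $1-\epsilon_*$. The proof of Theorem \ref{family} gives no gain beyond $\mathfrak g$ at non-quadratic cones in $\R^8$, and nothing better than $n-12+\sqrt2$ at cones in $\R^9$; compare \cite[Remark 1.8]{CMSW}.
\end{rmk}

\subsection{Outline of the paper}
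Section \ref{S:prelim} fixes notation, estimates the separation of disjoint minimizers, and sets up the linearization at quadratic cylinders. Theorems \ref{liouville}, \ref{family} and \ref{main} are proved, in this order, in Section \ref{S:proofs}. The Appendix states earlier results that we use.

\section{Preliminaries}\label{S:prelim}

\subsection{Minimizing boundaries and singular sets}
Throughout, $n\geqslant7$ and $k=n-7$. Constants $C,c>0$ depend only on $n$ unless we say otherwise. We identify a minimizing boundary with its support and use the standard compactness theory \cite{SimG}. Convergence is in the local Hausdorff sense, it is smooth and of multiplicity one near regular points, and limits of singular points are singular. The density ratios $\Theta_T(p,\rho)$ are monotone in $\rho$ and bounded by a dimensional constant.

If $N(A,\rho)$ is the least number of balls of radius $\rho$ that cover $A$, then
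\[
\dM A=\limsup_{\rho\to0}\frac{\log N(A,\rho)}{\log(1/\rho)} .
\]
The spine of a cone is the subspace of translations that preserve it. Following \cite{CN}, let $\mathcal S^l_\omega(T)$ be the set of $p\in\sing T$ such that, for all $\rho\leqslant\omega$, the current $\rho^{-1}(T-p)$ has flat distance greater than $\omega$ in $B_1$ from every minimizing cone with spine of dimension at least $l+1$.

\subsection{Separation of disjoint minimizers}
The two lemmas here are variants of results in \cite[Section 4]{CMSb} and \cite{CMSW}. For $p\in T$, let $\cR_T(p,\rho)$ be the set of points of $T\cap\partial B_\rho(p)$ with regularity scale at least $c_n\rho$. For a suitable $c_n>0$ this set is nonempty whenever $T$ is minimizing in $B_{2\rho}(p)$, and limits of such points are again such points \cite[Section 2 and Lemma 4.1]{CMSb}. Given a second minimizer $T'$, put
\[
\sep(p,\rho)=\rho^{-1}\dist(\cR_T(p,\rho),T').
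\]
Let $\mathscr C_l$ be the class of nonflat minimizing cones with spine of dimension at least $l$. Let $\mathscr N\subset\mathscr C_k$ consist of the cylinders over non-quadratic cones in $\R^8$. These classes are compact; for $\mathscr N$ this is because $\mathfrak g>0$ and the first eigenvalue is continuous.

\begin{lem}\label{positive}
Let $\mathscr K=\mathscr C_l$ and $0<\kappa<\kappa_{n-l}$, or let $\mathscr K=\mathscr N$ and $0<\kappa<2+\mathfrak g$. There is $K=K(n,\kappa)$ such that every positive Jacobi field $u$ on the regular part of a cone in $\mathscr K$ satisfies
\[
\sup_{\cR(0,1)}u\leqslant K\delta^\kappa\inf_{\cR(0,\delta)}u\qquad\text{for }0<\delta<1/n .
\]
\end{lem}

\begin{proof}
Write the cone as $\bC'\times\R^l$, with $l=k$ for $\mathscr N$. Put $m=n-l$ and use coordinates $(r\theta,y)$. By Proposition \ref{A:eigen}, the regular part of the link of $\bC'$ contains a smooth precompact domain on which the first Dirichlet eigenvalue of $-\Delta-|A|^2$ is less than $-\kappa(m-2-\kappa)$. Let $\varphi>0$ be the eigenfunction. By Green's formula, $V(r,y)=r^\kappa\int u(r\theta,y)\varphi(\theta)\,d\theta$ is a positive supersolution of
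\[
\partial_r^2+(m-1-2\kappa)r^{-1}\partial_r+\Delta_y .
\]
Since $m-2\kappa>2$, the solution $r^{2+2\kappa-m}$ blows up at $r=0$. So the minimum principle holds in $\{0<r<1/n,\ |y|<1\}$ with no condition at $r=0$. The function $1-2|y|^2+lr^2$ is a subsolution there, is at most $2$, and is negative where $|y|=1$. Hence $V(\delta,0)\geqslant\frac12\min_{|y|\leqslant1}V(1/n,y)$.

The Harnack inequality on the connected regular part now gives the claim for this cone. The domain and the Harnack constants can be chosen uniformly for nearby cones, and $\mathscr K$ is compact.
\end{proof}

We say that $T$ is \emph{$\zeta$-close to $\mathscr K$ at $(p,\rho)$} if $\rho^{-1}(T-p)\cap B_{1/\zeta}$ lies within distance $\zeta$ of a cone in $\mathscr K$.

\begin{lem}\label{separation}
Given $\mathscr K,\kappa,K,\delta$ as above, there are $\zeta,\Lambda>0$ with the following property. Let $T,T'$ be disjoint minimizing boundaries in $B_{\rho/\zeta}(p)$, with $p\in T$ and $T'\cap B_{\zeta\rho}(p)\neq\emptyset$. Then $\sep(p,\rho)\leqslant\Lambda\sep(p,\delta\rho)$. If $T$ is $\zeta$-close to $\mathscr K$ at $(p,\rho)$, then
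\[
\sep(p,\rho)\leqslant2K\delta^{1+\kappa}\sep(p,\delta\rho).
\]
\end{lem}

\begin{proof}
Take counterexamples with $p=0$, $\rho=1$ and $\Lambda=1/\zeta\to\infty$. The two limits are entire and contain $0$, so they coincide by Proposition \ref{A:max}. On compact subsets of the regular part, the difference of the two graphs has a sign. After normalization it subconverges, by the Harnack inequality, to a positive Jacobi field. This contradicts the failure of the first estimate. In the second case the limit belongs to $\mathscr K$, and we contradict Lemma \ref{positive}.
\end{proof}

\subsection{Quadratic cylinders}
Write $z=(x,y)\in\R^8\times\R^k$ and $r=|x|$. From now on $\bC=\bC_0\times\R^k$, where $\bC_0$ is the cone over $S^3\times S^3$ or $S^2\times S^4$. These are the minimizing quadratic cones in $\R^8$. We identify the spine with $\R^k$. The Jacobi operator $L$ of $\bC$ satisfies
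\begin{equation}\label{Lr}
Lr^{-a}=(a-2)(a-3)r^{-a-2}.
\end{equation}

Both cones are strictly minimizing, so \cite{HS} gives a foliation of $\R^{n+1}$ by $y$-invariant minimizing boundaries $H_a$, $a\in\R$; see \cite[Section 2]{ES} and \cite{CMSW}. Here $H_0=\bC$. For $a\neq0$ the leaf $H_a=|a|^{1/3}H_{\pm1}$ is smooth, has the rotational symmetries of $\bC_0$, and is asymptotic with derivatives to the graph of $ar^{-2}$ over $\bC$. On $H_{\pm1}$ the function $|x\cdot\nu|$ is a positive Jacobi field comparable to $r^{-2}$.

Define $h=a$ on $H_a$. Then $h$ is continuous, independent of $y$, and homogeneous of degree three. By Euler's identity and the asymptotics,
\begin{equation}\label{h}
cr^2\leqslant|\nabla h|\leqslant Cr^2\ \text{ off }\bC,\qquad h(\xi+s\nu_\bC)=(1+o(1))\,r(\xi)^2s\ \text{ as }s/r(\xi)\to0,\ \xi\in\bC .
\end{equation}
Allard's theorem therefore gives the following for small $\tau$.
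\begin{itemize}
\item[(G)] If $z\in T$, $r(z)>0$ and $|h-a|\leqslant\tau r(z)^3$ on $T\cap B_{r(z)/10}(z)$, then $T\cap B_{r(z)/20}(z)$ is a smooth graph over $H_a$ with scale invariant $C^3$ norm at most $C\tau$.
\end{itemize}

The eigenvalues of $-\Delta-|A|^2$ on the link $S^{m_1}\times S^{m_2}$ are
\[
\gamma(\gamma+5)=6j_1(j_1+m_1-1)/m_1+6j_2(j_2+m_2-1)/m_2-6,\qquad j_1,j_2=0,1,\dots
\]
The first three distinct values give $\gamma=-2$ (constants), $\gamma=0$ (translations) and $\gamma=1$ (rotations). The next two are $10,16$ for $S^3\times S^3$ and $9,12$ for $S^2\times S^4$. So the next degree $\gamma_*$ lies in $(7/5,8/5)$, and all later degrees exceed $7/4$. Let $\mathcal V$ be the space of Jacobi fields on $\bC_0$ of degree $\gamma_*$. Let $\mathcal W$ be the sum of $\mathcal V$ and the Jacobi fields on $\bC$ generated by rigid motions. Elements of $\mathcal W$ have mean zero on each set $\bC\cap\{r=r_0,\ y=y_0\}$.

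Call a Jacobi field $u$ on $\bC\cap B_1$ \emph{admissible} if $u/r\in L^2$. By \cite{SimL} and \cite[Section 2]{ES}, such a field is a sum of homogeneous Jacobi fields $r^{\gamma}\psi(\theta)P(r^2,y)$. Here $\psi$ is an eigenfunction as above, and $P$ is a polynomial determined by $P(0,y)$. Terms of different degrees are orthogonal in every $L^2(\bC\cap B_\rho)$. The terms of negative degree are $r^{-2}$ and $r^{-2}y_j$, and no degree is below $-2$.

Apply this expansion around points of the spine and use interior estimates. We find that $U=r^2u$ extends continuously to the spine, and that its \emph{trace} $\lambda(y)=U(0,y)$ satisfies
\begin{equation}\label{trace}
\sup_{B_\theta}|U|\leqslant C_\theta\|u\|_{L^2(B_1)}\ \ (\theta<1),\qquad |U-\lambda(0)-\nabla\lambda(0)\cdot y|\leqslant C|z|^2\|u\|_{L^2(B_1)}\ \text{ in }B_{1/2}.
\end{equation}
The list of degrees also gives:
\begin{itemize}
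\item[(J)] If $u$ is a Jacobi field on all of $\bC$ and $\sup_{B_R}|U|=O(R^{15/4})$ as $R\to\infty$, then $\lambda$ is a polynomial of degree at most three. If in addition $\lambda\equiv0$, then $u\in\mathcal W$.
\end{itemize}

\subsection{Models and linearization}
For $\beta\in\mathcal V$ define a map $\Phi_\beta$ by
\[
\Phi_\beta(\xi+s\nu_\bC)=\xi+\big(s-\chi(s/r(\xi))\beta(\xi)\big)\nu_\bC
\]
in a conical neighborhood of $\bC$, and by the identity elsewhere. Here $\chi$ is a fixed even cutoff with small support, equal to $1$ near $0$. Put $h_\beta=h\circ\Phi_\beta$. For small $\beta$, its zero set in $B_1$ is the graph of $\beta$. For $|\beta|,|\beta'|\leqslant1$ we have $|h_\beta-h_{\beta'}|\leqslant C|\beta-\beta'|r^3$ in $B_1$. Rescaling $B_\rho$ to $B_1$ replaces $\beta$ by $\rho^{\gamma_*-1}\beta$.

A \emph{model} is a pair $(g,\beta)$ with $g$ a rigid motion. Its surface is $\{h_\beta\circ g=0\}$. Composing $g$ with a symmetry of $\bC$, and transforming $\beta$ accordingly, does not change $|h_\beta\circ g|$. So if $g^{-1}\bC$ is close to $\bC$ we may take $g=\exp Z$, with $Z$ small and in a fixed dilation invariant complement of the Lie algebra of symmetries of $\bC$.

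The height of the surface over $\mathcal K=\bC\cap\{\frac14\leqslant r\leqslant\frac12,\ |y|\leqslant\frac12\}$ depends smoothly on $(Z,\beta)$. Its differential at $0$ is an isomorphism onto $\mathcal W$, and nonzero elements of $\mathcal W$ take both signs on $\mathcal K$. Hence, for small parameters and $\tau\geqslant0$:
\begin{itemize}
\item[(M)] If the heights of two models satisfy $w_1\leqslant w_2+\tau$ on $\mathcal K$, then $|Z_1-Z_2|+|\beta_1-\beta_2|\leqslant C\tau$.
\end{itemize}

Fix a small $c_0>0$. The \emph{height} $w(\xi)$ of a minimizer $T$ at $\xi\in\bC$ is the number $s$ with $|s|\leqslant c_0r(\xi)$ and $\xi+s\nu_\bC\in T$, if there is exactly one such number. Otherwise it is $0$.

\begin{lem}\label{approx}
Let $T$ be a minimizing boundary in $B_1$ that meets $B_{1/2}$. Suppose $|h_\beta|\leqslant\epsilon$ on $T$ and $|\beta|^2\leqslant\epsilon\leqslant\epsilon_0(n)$. Then there is an admissible Jacobi field $u$ on $\bC\cap B_{3/4}$ with $|u|\leqslant C\epsilon r^{-7/3}$ such that, where $r\geqslant C\epsilon^{1/3}$, $T$ is the graph of $w$ and
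\begin{equation}\label{pointwise}
|w-\beta-u|\leqslant C\epsilon^{10/9}r^{-7/3}+C|\beta|^2r^{-2}.
\end{equation}
If $\beta=0$, then $\|w-u\|_{L^2(\bC\cap B_{3/4})}\leqslant C\epsilon^{10/9}$.
\end{lem}

\begin{proof}
By compactness $T$ is close to $\bC$. Let $r_0$ be a large dimensional multiple of $\epsilon^{1/3}$. By (G) and connectedness, $T$ is the graph of $w$ on $B_{7/8}\cap\{r\geqslant r_0/2\}$. By \eqref{h}, $v=w-\beta$ satisfies $|v|\leqslant C\epsilon r^{-2}$ there.

The graph of $\beta$ has mean curvature $O(|\beta|^2r^{-1/5})$. So Schauder estimates give $r|\nabla v|+r^2|\nabla^2v|\leqslant C\epsilon r^{-2}$ on $B_{3/4}\cap\{r\geqslant r_0\}$. The minimal surface equation then yields
\begin{equation}\label{nonlinear}
|Lv|\leqslant C\epsilon^2r^{-7}+C|\beta|^2r^{-1/5}.
\end{equation}
Let $\phi(r)$ be a standard cutoff, equal to $0$ for $r\leqslant r_0$ and to $1$ for $r\geqslant2r_0$. Then
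\[
|L(\phi v)|\leqslant C\epsilon^{10/9}r^{-13/3}+C|\beta|^2r^{-2}.
\]
By \eqref{Lr}, $Lr^{-7/3}=-\frac29r^{-13/3}$ and $L(r^{-2}-1)=-6r^{-2}$. With these barriers we solve $Lv'=L(\phi v)$ on an exhaustion of $\reg\bC\cap B_{3/4}$, with zero boundary values. In the limit we get a solution with $|v'|\leqslant C\epsilon^{10/9}r^{-7/3}+C|\beta|^2r^{-2}$. Take $u=\phi v-v'$. It is admissible because $r^{-10/3}\in L^2(\bC\cap B_1)$.

If $\beta=0$, then $|w|\leqslant C\epsilon r^{-2}$ on all of $\bC\cap B_{3/4}$, so $\|(1-\phi)w\|_{L^2}\leqslant C\epsilon^{3/2}$.
\end{proof}

The next lemma is a non-concentration estimate of the kind proved in \cite{Sze,ES} for $\beta=0$.

\begin{lem}\label{linear}
Let $T_i,\beta_i,\epsilon_i$ be as in Lemma \ref{approx}, with $\epsilon_i\to0$ and $|\beta_i|^2=o(\epsilon_i)$. Along a subsequence, $(w_i-\beta_i)/\epsilon_i$ converges locally smoothly to an admissible Jacobi field $u$, and
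\[
h_{\beta_i}(z_i)/\epsilon_i\to U(z)\qquad\text{whenever }z_i\in T_i,\ z_i\to z\in\bar B_{1/2}.
\]
If the points $z_i$ are singular, then $z$ lies on the spine and $\lambda(z)=0$.
\end{lem}

\begin{proof}
Let $u_i$ be given by Lemma \ref{approx}. Along a subsequence $u_i/\epsilon_i\to u$ locally smoothly, and in $L^2$ by dominated convergence. By \eqref{trace}, $r^2u_i/\epsilon_i\to U$ uniformly in $B_{2/3}$. If $r(z_i)\epsilon_i^{-1/3}\to\infty$, the claim follows from \eqref{pointwise} and \eqref{h}.

Suppose instead that $r(z_i)\epsilon_i^{-1/3}$ stays bounded. Dilate $T_i$ by $\epsilon_i^{-1/3}$ about $(0,y(z_i))$. The limit is an entire minimizer $M$. By \eqref{pointwise}, $h\to\lambda(z)$ on $M$ as $r\to\infty$, uniformly in $y$. If $a=\sup_Mh>\lambda(z)$, then a limit of $y$-translates of $M$ touches $H_a$ from one side. It equals $H_a$ by Proposition \ref{A:max}, which contradicts its behavior as $r\to\infty$. The same argument applies to $\inf_Mh$. So $h\equiv\lambda(z)$ on $M$, which proves the claim.

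Now let the $z_i$ be singular. By (G), $r(z_i)\leqslant C\epsilon_i^{1/3}$, so we are in the second case and $M$ is singular. Since $M\subset H_{\lambda(z)}$, this forces $\lambda(z)=0$.
\end{proof}

Together with \eqref{trace}, Lemma \ref{linear} gives, by contradiction, the following estimate when $\beta=0$ and $\sup_{T\cap B_1}|h|$ is small:
\begin{equation}\label{absorb}
\sup_{T\cap B_{1/4}}|h|\leqslant C\|w\|_{L^2(\bC\cap B_{1/2})}+\tfrac1{100}\sup_{T\cap B_1}|h| .
\end{equation}

\section{Proof of Results}\label{S:proofs}

\subsection{Proof of Theorem \ref{liouville}}
Suppose that $M$ has a singular point. We show that $M=\bC$.

\smallskip
\noindent\textbf{Step 1: approximation by affine functions.}
For $q$ on the spine let $D(q,R)=\sup_{M\cap B_R(q)}|h|$. After a dilation we may assume that $D(0,R)\leqslant\frac12R^{11/10}$ for $R\geqslant1$. Fix a large $R_0=R_0(n)$. Let $R_q$ be the least $R\geqslant R_0$ such that $D(q,R')\leqslant(R')^{11/10}$ for all $R'\geqslant R$. It is finite for every $q$.

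By downward induction on the scale, $M$ meets $B_{R/2}(q)$ for all $R\geqslant R_q$. So Lemma \ref{approx} and \eqref{absorb} apply in these balls. The graphical regions overlap as $R$ increases. We can therefore orient $M$ so that its normal $\nu$ points toward increasing $h$ in all of them.

Let $N(q,R)$ be the minimum, over affine functions $\ell(y)$, of
\[
R^{2-n/2}\|w-r^{-2}\ell\|_{L^2(\bC\cap B_R(q))}.
\]
Apply Lemma \ref{approx} in $B_{2R}(q)$. In this normalization its error is $CR^3(R^{11/10-3})^{10/9}=CR^{8/9}$. The terms of an admissible field that are not of the form $r^{-2}\ell$ have nonnegative degree. Hence
\[
N(q,R/2)\leqslant\tfrac14N(q,R)+CR^{8/9}\qquad(R\geqslant R_q).
\]
Since $N(q,R)\leqslant CR^{11/10}$, iterating from infinity gives $N(q,R)\leqslant CR^{8/9}$.

The minimizing affine functions at comparable scales thus differ by $CR^{8/9}$ on $B_R(q)$. Their slopes converge at the rate $R^{-1/9}$ to a vector $b\in\R^k$. Comparing $B_R(q)$ with $B_{2R}(0)$ for large $R$ shows that $b$ does not depend on $q$. So for $R\geqslant R_q$ there are numbers $a_{q,R}$ with
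\begin{equation}\label{affine}
\begin{gathered}
\big\|w-r^{-2}(a_{q,R}+b\cdot(y-q))\big\|_{L^2(\bC\cap B_R(q))}\leqslant CR^{n/2-10/9},\\
|a_{q,R}|\leqslant CR^{11/10},\qquad |a_{q,R'}-a_{q,R}|\leqslant CR^{8/9}\quad\text{for }R\leqslant R'\leqslant2R.
\end{gathered}
\end{equation}
Iterating \eqref{absorb} along the radii $4^jR$ gives
\begin{equation}\label{D}
D(q,R)\leqslant C\big(|a_{q,R}|+|b|R+R^{8/9}\big).
\end{equation}
In the rest of the proof, constants may depend on $M$ but not on $q$ or $R$. By \eqref{affine}, \eqref{D} and Lemma \ref{linear},
\begin{equation}\label{uniform}
\sup_{M\cap B_R(q)}|h-a_{q,R}-b\cdot(y-q)|=o(|a_{q,R}|+R)
\end{equation}
as $R\to\infty$, uniformly among all $q$ with $R_q\leqslant R$.

\smallskip
\noindent\textbf{Step 2: the case $b=0$.}
By \eqref{affine} and \eqref{D}, $D(0,R)=O(R^{8/9})$. Apply Lemma \ref{linear} to blow-downs of $M$, normalized by $D(0,R)$. The singular point converges to $0$, so every limit has $\lambda(0)=0$. By \eqref{trace}, it satisfies $|U|\leqslant C|z|$ near $0$. Hence for some small fixed $\vartheta$ and all large $R$,
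\[
D(0,\vartheta R)\leqslant\vartheta^{9/10}D(0,R).
\]
Since $9/10>8/9$, iteration gives $D\equiv0$. So $M=\bC$.

From now on assume $b\neq0$; we will reach a contradiction. Put $\be=(0,b/|b|)$, and let $f=-\nu\cdot\be$. This is a Jacobi field on $\reg M$ with $|f|\leqslant1$. For $z=(x,y)\in M$ let $\varrho(z)=\max\{|x|,R_{(0,y)}\}$.

\smallskip
\noindent\textbf{Step 3: there is $R_1$ such that, if $\varrho(z)\geqslant R_1$, then $z$ is regular and $f(z)>0$.}
Let $q=(0,y(z))$ and $R=\varrho(z)$, and put $r_1=R^{1-1/(9n)}$. Consider $v=w-r^{-2}(a_{q,4R}+b\cdot(y-q))$ on $B_{2R}(q)\cap\{r\geqslant r_1/2\}$. Interior estimates, \eqref{nonlinear} and \eqref{affine} give
\[
|\nabla v|\leqslant Cr^{-1}(R/r)^{n/2}R^{-10/9}+CR^{11/5}r^{-6}=o(R^{-2}).
\]
Thus $\partial_\be w\geqslant cR^{-2}$ there, and
\begin{equation}\label{outer}
f\geqslant cR^{-2}\quad\text{on }M\cap B_{3R/2}(q)\cap\{r\geqslant r_1\}.
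\end{equation}
This settles the case $r(z)\geqslant r_1$.

Otherwise $R=R_q>R_0$. By the definition of $R_q$ we have $D(q,R)\geqslant(R/2)^{11/10}$. So $a=a_{q,R}$ satisfies $|a|\geqslant cR^{11/10}$ by \eqref{D}, and $h=(1+o(1))a$ on $M\cap B_R(q)$ by \eqref{uniform}. In particular $r^3\geqslant c|a|$ there. By (G), $M\cap B_{R/2}(q)$ is a smooth graph over $H_a$ with scale invariant norm $o(1)$.

We construct a supersolution on the leaves. Parametrize the profile curve of $H_{\pm1}$ by arclength $s\geqslant0$. Let $\varphi=|x\cdot\nu|$, and let $J(s)$ be $\varphi^2$ times the volume of the orbit. Then $J$ is comparable to $s^2$ for large $s$. The function
\[
\Psi=\varphi\int_s^\infty J(s')^{-1}\int_0^{s'}J\,r^{-7/3}\,ds''\,ds'
\]
is comparable to $r^{-7/3}$, and the Jacobi operator maps it to $-\varphi r^{-7/3}$. Rescale $\Psi$ to $H_a$ and transplant it to $M$. For large $R$ we obtain a function comparable to $r^{-7/3}$ with
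\[
L_M\Psi\leqslant-cr^{-2}\Psi,\qquad|\nabla\Psi|\leqslant Cr^{-1}\Psi .
\]
For small fixed $\mu>0$, the function $G=\Psi\exp\big(\mu\sqrt{1+|y-q|^2/r_1^2}\big)$ then satisfies $L_MG<0$ on $\Omega=M\cap\{r<r_1,\ |y-q|<R/4\}$. So $L_M$ satisfies the maximum principle on $\Omega$.

Since $L_M1\geqslant0$, the function $f-cR^{-2}$ is a supersolution. It is nonnegative where $r=r_1$, by \eqref{outer}, and it is at least $-2$ where $|y-q|=R/4$. Comparison with a multiple of $-G$ gives
\[
f(z)\geqslant cR^{-2}-CR^{7/3}\exp\big(-\mu R^{1/(9n)}/4\big)>0 .
\]

\smallskip
\noindent\textbf{Step 4: $M\cap(M+t\be)=\emptyset$ for all $t>0$.}
Suppose not, and let $t_*\in(0,\infty]$ be the supremum of the $t$ for which this fails. Choose $t_i\to t_*$ and points $z_i,\,z_i+t_i\be\in M$.

The closed segment joining these two points contains a point $z_i'\in M$ with $\varrho(z_i')<R_1$. Indeed, otherwise Step 3 shows that the segment meets $M$ transversally in finitely many points, with $f>0$ at each. But $M$ is a boundary, so the signs at consecutive crossings alternate.

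Let $q_i=(0,y(z_i'))$. Then $R_{q_i}<R_1$, so $|a_{q_i,R}|\leqslant CR^{8/9}$ for $R\geqslant R_1$. By \eqref{uniform},
\begin{equation}\label{slope}
\sup_{M\cap B_R(q_i)}|h-b\cdot(y-q_i)|=o(R)\quad\text{as }R\to\infty,\text{ uniformly in }i.
\end{equation}
We have $h(z_i)=h(z_i+t_i\be)$, and both points lie in $B_{t_i+R_1}(q_i)$. So \eqref{slope} shows that $t_*<\infty$.

Let $M'$ be a subsequential limit of $M-q_i$. Then $M'$ meets $M'+t_*\be$. On the other hand, $M-q_i$ is disjoint from $M-q_i+(t_*+1/i)\be$. By Proposition \ref{A:max}, $M'=M'+t_*\be$. So $M'$ contains a sequence $z+jt_*\be$, $j\in\mathbb N$, on which $h$ is constant. This contradicts \eqref{slope}.

\smallskip
\noindent\textbf{Step 5: conclusion.}
By Step 4 and connectedness, all translates $M+t\be$ with $t>0$ lie on the same side of $M$. So $f$ does not change sign, and $f>0$ on $\reg M$ by Step 3 and the strong maximum principle.

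Let $p\in\sing M$ and $m(\rho)=\inf_{\cR_M(p,\rho)}f$. Blow-ups of $f/m(\rho)$ at $p$ are positive Jacobi fields on nonflat cones. By Lemma \ref{positive}, there is $\delta$ with $m(\delta\rho)\geqslant2m(\rho)$ for all small $\rho$. This contradicts $f\leqslant1$. \qed

\subsection{Proof of Theorem \ref{family}}
We first use Theorem \ref{liouville} to locate singular points in the linear limit.

\begin{prop}\label{critical}
In Lemma \ref{linear}, if $z\in B_{1/2}$ is a limit of singular points, then $\lambda(z)=0$ and $\nabla\lambda(z)=0$.
\end{prop}

\begin{proof}
Let $T$ be a minimizing boundary in $B_1$ with a singular point $(x_0,0)$. Let $|\beta|\leqslant1$ and $D(\rho)=\sup_{T\cap B_\rho}|h_\beta|$. We claim that
\begin{equation}\label{growth}
D(\rho)\leqslant C\rho^{11/10}\big(D(1)+|\beta|^2\big)\qquad\text{for }4|x_0|\leqslant\rho\leqslant1,\ \rho>0 .
\end{equation}
Apply this around the projections of the singular points to the spine. It gives $|U|\leqslant C\rho^{11/10}$ in $B_\rho(z)$ for small $\rho$, and the proposition follows from \eqref{trace}.

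Take a sequence of counterexamples to \eqref{growth}. Choose $\rho_i$ at which $\rho^{-11/10}D_i(\rho)$ is at least half of its supremum over the stated range. This supremum is finite because $D_i(\rho)\leqslant C\rho^3$. Necessarily $\rho_i\to0$.

Rescale $B_{\rho_i}$ to $B_1$ and put $\epsilon_i=\rho_i^{-3}D_i(\rho_i)\leqslant C$. The rescaled fields $\beta_i$ satisfy $|\beta_i|^2=o(\epsilon_i)$. The rescaled functions satisfy
\[
D_i(1)=\epsilon_i,\qquad D_i(R)\leqslant2\epsilon_iR^{11/10}\quad\text{for }4|x_{0,i}|\leqslant R\leqslant1/\rho_i .
\]

If $\epsilon_i\to0$ along a subsequence, then $x_{0,i}\to0$ by (G). Lemma \ref{linear}, applied on larger and larger balls, gives a Jacobi field $u\neq0$ on $\bC$ with $\sup_{B_R}|U|\leqslant2R^{11/10}$ for all $R>0$. This is impossible, since $11/10-2$ is not one of the degrees in the expansion of $u$.

Otherwise the rescaled minimizers subconverge to a singular entire minimizer $M\neq\bC$ on which $|h|\leqslant C(1+|z|)^{11/10}$. This contradicts Theorem \ref{liouville}.
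\end{proof}

Now let $(T_t)$ be as in Theorem \ref{family}. Let $S$ be the union of the sets $B_1\cap\sing T_t$. Each $p\in S$ lies on exactly one minimizer $T=T_{t(p)}$. For $\rho\leqslant1$ define
\[
e(p,\rho)=\min\Big\{1,\ \inf\Big(\rho^{-3}\sup_{T\cap B_\rho(p)}|h_\beta\circ g|+\big(\rho^{\gamma_*-1}|\beta|\big)^{15/8}\Big)\Big\}.
\]
The infimum is over both cones $\bC_0$ and all models with $|g(p)|\leqslant\rho$. This quantity is scale invariant. Put
\[
E(p,\rho)=\max\Big\{\rho^{3/4},\ \sup_{\rho\leqslant s\leqslant1}(\rho/s)^{3/4}e(p,s)\Big\}.
\]
If $E(p_i,\rho_i)\to0$, then $\rho_i\to0$, and by (G) the rescalings at $(p_i,\rho_i)$ subconverge to a rotated quadratic cylinder.

\begin{lem}\label{common}
For every $R\geqslant1$ there is $\epsilon(R)>0$ with the following property. Let $p,p'\in S$ lie on $T,T'$, with $|p-p'|\leqslant\rho$ and $E(p,\rho),E(p',\rho)\leqslant\epsilon\leqslant\epsilon(R)$. Rescale so that $\rho=1$. Choose coordinates in which $y(p)=0$ and a model $(\mathrm{id},\beta)$ realizes $e(p,1)$ up to an error $\epsilon$. Then
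\[
|\beta|\leqslant(2\epsilon)^{8/15},\qquad\sup_{T'\cap B_R}|h_\beta|\leqslant C\epsilon R^{15/4},
\]
where $C$ does not depend on $R$. In particular $\sep(p,\rho)\leqslant C\epsilon$ if $\epsilon$ is small.
\end{lem}

\begin{proof}
The bound on $\beta$ holds by definition. By (G), $|p|\leqslant C\epsilon^{1/3}$.

For $s=1,2,4,\dots$ up to $8R$ we have $e(p,s)\leqslant\epsilon s^{3/4}$; choose models that realize this bound up to a factor two. For small $\epsilon$ they are all close to $\bC$, so they have parameters $(Z_s,\beta_s)$. Over $s\mathcal K$, the heights of the models at scales $s$ and $2s$ both differ from that of $T$ by at most $C\epsilon s^{7/4}$. By the rescaled form of (M):
\begin{itemize}
\item the translation part of $Z_{2s}-Z_s$ is $O(\epsilon s^{7/4})$;
\item its rotation part is $O(\epsilon s^{3/4})$;
\item $|\beta_{2s}-\beta_s|=O(\epsilon s^{7/4-\gamma_*})$.
\end{itemize}
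Since $\gamma_*<7/4$, summing over $s$ and using \eqref{h} gives the estimate for $T$. The same argument gives it for $T'$ relative to its own model at scale one.

By Proposition \ref{A:max} and compactness, that model is also close to $\bC$. Over $\mathcal K$ the heights of $T$ and $T'$ are ordered or equal, and each differs from the height of its model by at most $C\epsilon$. By (M), the parameters of the two models differ by at most $C\epsilon$. This gives the estimate for $T'$.

Finally, $\cR_T(p,1)$ stays away from the spine, and there both heights are $\beta+O(\epsilon)$.
\end{proof}

\begin{prop}\label{dichotomy}
There is $C=C(n)$, and for each $\delta\in(0,1)$ there is $\epsilon_1>0$, with the following property. Let $X\subset S$ have diameter at most $\rho$, and suppose $E(\cdot,\rho)\leqslant\epsilon\leqslant\epsilon_1$ on $X$. Then one of the following holds.
\begin{enumerate}[(1)]
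\item $X$ is a union of at most $C\delta^{-k}$ sets of diameter at most $\delta\rho$, and $E(\cdot,\delta\rho)\leqslant C\delta^{3/4}\epsilon$ on $X$.
\item $X$ is a union of at most $C\delta^{1-k}$ sets of diameter at most $\delta\rho$, and $E(\cdot,\delta\rho)\leqslant C\delta^{-1}\epsilon$ on $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\delta$. It suffices to show that any sequence $X_i$ with $\epsilon_i\to0$, possibly from different families, has a subsequence along which (1) or (2) holds. Pick $p_i\in X_i$ and normalize as in Lemma \ref{common}. Since $|\beta_i|^2=o(\epsilon_i)$, Lemma \ref{linear} gives a Jacobi field $u$ on $\bC$ with $\sup_{B_R}|U|\leqslant CR^{15/4}$ for $R\geqslant1$. By (J), its trace $\lambda$ is a polynomial of degree at most three.

Now take any points $p_i'\in X_i$, lying on $T_i'$, along any further subsequence. Using the same $\beta_i$, we get a limit $u'$ with the same bound, and $p_i'\to q'$ for some $q'$ on the spine. The difference $u'-u$ does not change sign. So it is a multiple of $r^{-2}$ by Proposition \ref{A:positive}, and $\lambda'-\lambda$ is constant. Proposition \ref{critical} gives
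\begin{equation}\label{crit}
\lambda'(q')=0,\qquad\nabla\lambda(q')=\nabla\lambda'(q')=0 .
\end{equation}
In the rescaled picture we also have, by the definition of $E$,
\begin{equation}\label{Estep}
E(p_i',\delta)\leqslant\max\Big\{\delta^{3/4}\epsilon_i,\ \sup_{\delta\leqslant s\leqslant1}(\delta/s)^{3/4}e(p_i',s)\Big\}.
\end{equation}

Suppose first that $\lambda$ is constant. Then $\lambda'\equiv0$, so $u'\in\mathcal W$ by (J). Changing the parameters of the model by $O(\epsilon_i)$ makes the limit field of $T_i'$ vanish. By Lemma \ref{linear}, the new model satisfies $|h_\beta\circ g|=o(\epsilon_i)$ on $T_i'\cap B_3$. Since $\frac{15}{8}(\gamma_*-1)>\frac34$, we get
\[
e(p_i',s)\leqslant o(\epsilon_i)+Cs^{3/4}\epsilon_i\qquad\text{uniformly for }\delta\leqslant s\leqslant1 .
\]
The points $p_i'$ were arbitrary and approach the spine. With \eqref{Estep}, this gives (1) for large $i$.

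Suppose next that $\lambda$ is not constant. By \eqref{crit}, the sets $X_i$ accumulate only on the zero set in $\R^k$ of a nonzero polynomial $\partial_j\lambda$ of degree at most two. The part of that zero set in $B_2$ is covered by $C\delta^{1-k}$ balls of radius $\delta/4$ \cite{Won}. By \eqref{crit} and \eqref{trace}, $|U'|\leqslant C|z-q'|^2$ in $B_2(q')$. So Lemma \ref{linear} gives $e(p_i',s)\leqslant Cs^{-1}\epsilon_i$ for $\delta\leqslant s\leqslant1$ and large $i$. With \eqref{Estep}, this gives (2).
\end{proof}

The remaining scales are handled by cone splitting, as in \cite{CMSb,Li}. Call $(p,\rho)$ \emph{$\eta$-conical} if $\rho\leqslant\eta$ and $\Theta_T(p,\rho/\eta)-\Theta_T(p,\eta\rho)\leqslant\eta$.

\begin{lem}\label{types}
Given $\delta,\zeta,\epsilon_1$, there is $\eta>0$ such that every $\eta$-conical pair $(p,\rho)$ with $E(p,\rho)>\epsilon_1$ has a \emph{type} $l\in\{0,\dots,k\}$ with the following two properties.
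\begin{enumerate}[(a)]
\item At $(p,\rho)$, $T$ is $\zeta$-close to $\mathscr C_l$ if $l<k$, and to $\mathscr N$ if $l=k$.
\item All $p'\in S\cap\bar B_\rho(p)$ for which $(p',\rho)$ is $\eta$-conical lie within $\delta\rho$ of one $l$-plane.
\end{enumerate}
\end{lem}

\begin{proof}
Take counterexamples with $\eta\to0$. The rescalings subconverge to a nonflat minimizing cone. It is not a quadratic cylinder, since otherwise $E(p,\rho)\to0$. Let $l$ be the dimension of its spine. Then (a) holds eventually. For points $p'$ as in (b), the rescaled minimizers through them subconverge to nonflat cones with vertices at the limits of $p'$. By Proposition \ref{A:max} these vertices lie on the spine. So (b) holds eventually as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Put $d=n-10-\epsilon_*$ and fix a small $\sigma>0$. Apply Lemma \ref{positive} with $\kappa=\kappa_{n-l}-\sigma$ for each $\mathscr C_l$, and with $\kappa=2+\mathfrak g-\sigma$ for $\mathscr N$ if this class is nonempty. We write $C_\sigma$ for constants that depend only on $n$ and $\sigma$.

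Let $\delta$ be small, to be fixed in terms of $C_\sigma$. Choose $\zeta,\Lambda$ by Lemma \ref{separation} for all these classes. Choose $\epsilon_1$ by Proposition \ref{dichotomy}, so small that $E\leqslant\epsilon_1$ implies $\zeta$-closeness to $\mathscr C_k$ and the last assertion of Lemma \ref{common}. Choose $\eta$ by Lemma \ref{types}. Put $\rho_j=\delta^j\min\{\eta,\zeta\}$. By monotonicity, each $p\in S$ has at most $J=J(n,\delta,\eta)$ indices $j$ for which $(p,\rho_j)$ is not $\eta$-conical.

\smallskip
\noindent\textbf{The cells.}
For each $j$ we partition $S$ into finitely many cells $X$ of diameter at most $\rho_j$. Each cell carries numbers $\epsilon\in(0,\epsilon_1]$, $W>0$ and an integer $i$, such that for all $p\in X$:
\begin{enumerate}[(i)]
\item $\min\{E(p,\rho_j),\epsilon_1\}\leqslant\epsilon$;
\item $|t'-t(p)|\leqslant W\sep(p,\rho_j)$ for every $T'=T_{t'}$ that meets $B_{\zeta\rho_j}(p)$;
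\item at least $i$ of the pairs $(p,\rho_0),\dots,(p,\rho_{j-1})$ are not $\eta$-conical.
\end{enumerate}
The \emph{weight} of the cell is $W\epsilon^{4/7}A^{-i}$, where $A$ is a large constant. For $j=0$ take any finite partition, with $\epsilon=\epsilon_1$, $W=\rho_0$ and $i=0$. Then (ii) holds because $\dist(T_s,T_t)\geqslant|s-t|$.

Given a cell $X$ of generation $j$, we split it into the following parts and subdivide each part. Property (ii) for the new cells always comes from Lemma \ref{separation}.

\emph{Points with $E(p,\rho_j)\leqslant\epsilon_1$.} On this part $E\leqslant\epsilon$, and we subdivide by Proposition \ref{dichotomy}. The new $\epsilon$ is the minimum of $\epsilon_1$ and the bound given there. The new $W$ is $C_\sigma\delta^{3-\sigma}W$. The two alternatives of that proposition give the same factor, because
\[
\delta^{-k}(\delta^{3/4})^{4/7}=\delta^{1-k}(\delta^{-1})^{4/7}=\delta^{-k+3/7}.
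\]
So the new cells have total weight at most $C_\sigma\delta^{-(n-10-3/7)-\sigma}$ times that of $X$.

The other parts are nonempty only if $\epsilon=\epsilon_1$. We keep this value of $\epsilon$ for them.

\emph{Remaining $\eta$-conical points of type $l$.} By Lemma \ref{types}, this part splits into $C\delta^{-l}$ new cells. The new $W$ is $C_\sigma\delta^{1+\kappa}W$, with the $\kappa$ chosen for the class in (a). The total weight is multiplied by at most $C_\sigma\delta^{-d_l-\sigma}$, where
\[
d_l=l-1-\kappa_{n-l}\leqslant n-12+\sqrt2\quad(l<k),\qquad d_k=n-10-\mathfrak g .
\]
Note that $d_l\leqslant d$ for all $l$.

\emph{All remaining points.} This part splits into $C\delta^{-n-1}$ new cells. We replace $W$ by $\Lambda W$ and $i$ by $i+1$. For $A$ large, their total weight is at most $\delta^{-d}$ times that of $X$.

Altogether, the total weight is multiplied by at most $C_\sigma\delta^{-d-\sigma}$ in each generation. Fix $\delta$ so that $C_\sigma\leqslant\delta^{-\sigma}$. Since $i\leqslant J$ for every nonempty cell, we obtain
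\begin{equation}\label{sum}
\sum_{\text{cells of generation }j}W\epsilon^{4/7}\leqslant C'\rho_j^{-d-2\sigma}.
\end{equation}
Here and below $C'$ does not depend on $j$.

\smallskip
\noindent\textbf{Counting on a typical leaf.}
Split each cell of generation $j$ into a bounded number of pieces of diameter less than $\zeta\rho_j$. If $p,p'$ lie in one piece, then $\sep(p,\rho_j)\leqslant C'\epsilon$ for the minimizer through $p'$. This follows from Lemma \ref{common} if $\epsilon<\epsilon_1$, and from $\sep\leqslant2$ if $\epsilon=\epsilon_1$. By (ii), the values of $t$ on the piece lie in an interval of length $C'W\epsilon\leqslant C'W\epsilon^{4/7}$.

Let $N_j(t)$ be the number of these intervals that contain $t$. Then $B_1\cap\sing T_t$ is covered by $N_j(t)$ balls of radius $\rho_j$. By \eqref{sum},
\[
\int_\R\sum_j\rho_j^{d+3\sigma}N_j(t)\,dt<\infty .
\]
So $\rho_j^{d+3\sigma}N_j(t)\to0$ for almost every $t$. If $d+3\sigma<0$, this forces $N_j(t)=0$ for large $j$. Otherwise it bounds the Minkowski dimension by $d+3\sigma$. Letting $\sigma\to0$ along a sequence proves the first estimate.

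For the strata, fix $l\leqslant n-8$ and $\omega>0$, and replace $S$ by the union of the sets $B_1\cap\mathcal S^l_\omega(T_t)$. Take $\epsilon_1$ and $\eta$ small, depending also on $\omega$. Then $E>\epsilon_1$ at all points of this set and all scales $\rho_j$. The limit cones in the proof of Lemma \ref{types} now have spines of dimension at most $l$, so only types at most $l$ occur. Since $d_{l'}$ increases with $l'<k$, the same argument applies with $d_l$ in place of $d$. Finally let $\omega\to0$ along a sequence.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume $n\geqslant7$. Take the family $(\Gamma_s)$ of Proposition \ref{A:family}. We claim that minimizers $T,T'$ with boundaries $\Gamma_s,\Gamma_{s'}$ satisfy
\begin{equation}\label{lip}
\dist(T,T')\geqslant c|s-s'|,
\end{equation}
where $c>0$ depends only on the family.

Let $s\neq s'$, and let $v$ be a shortest vector from $T$ to $T'$. Among the points $z\in T$ with $z+v\in T'$, choose one that maximizes $|z|$. Suppose neither $z$ nor $z+v$ is a boundary point. Then both are regular, since their tangent cones lie in half-spaces. By the strong maximum principle, $T+v$ and $T'$ agree near $z+v$. So $|z|^2$ has a local maximum on a minimal hypersurface, which is impossible. Hence one of the two points lies on a boundary, and \eqref{lip} follows from Proposition \ref{A:family}(b).

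Cover the union of all singular sets by finitely many balls $B_{r_0/2}(p)$, with $p$ and $r_0$ as in Proposition \ref{A:family}(c). Fix one of these balls. Let $I$ be the set of $s$ for which some minimizer with boundary $\Gamma_s$ violates one of the asserted bounds in this ball. Choose one such minimizer for each $s\in I$. After a dilation and a linear change of parameter, \eqref{lip} shows that Theorem \ref{family} applies to the chosen minimizers. So $I$ is a null set.

The upper Minkowski dimension of a finite union is the largest of the dimensions. Hence $\Gamma'=\Gamma_s$ has the required properties for almost every $s$. \qed

\appendix
\section{Appendix}
We state here the earlier results used above. The first combines the connectedness theorem of Bombieri--Giusti, Simon's strong maximum principle, and the density rigidity of \cite[Proposition 3.3]{CMSa}.

\begin{prop}[\cite{BG,SimM,CMSa}]\label{A:max}
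A minimizing boundary in $\R^{n+1}$ has connected regular part. Let $T,T'$ be minimizing boundaries in $\R^{n+1}$ that are limits of minimizing boundaries $T_i,T_i'$, where each pair $T_i,T_i'$ is disjoint or equal.
\begin{enumerate}[(a)]
\item If $T\cap T'\neq\emptyset$, then $T=T'$ as sets.
\item If $T$ and $T'$ are nonflat cones with vertices $0$ and $p$, then $T=T'$ and $p$ lies on the spine.
\end{enumerate}
\end{prop}

\begin{prop}[\cite{Zhu,CMSW}]\label{A:eigen}
For a nonflat minimizing cone in $\R^{m+1}$, the bottom of the Dirichlet spectrum of $-\Delta-|A|^2$ on the regular part of the link is at most $-(m-1)=-\kappa_m(m-2-\kappa_m)$. For $m=7$, the gap $\mathfrak g$ defined in the Introduction is positive.
\end{prop}

\begin{prop}[{\cite[Section 2]{ES}}]\label{A:positive}
Let $u\geqslant0$ be a Jacobi field on a quadratic cylinder $\bC$ as in Section \ref{S:prelim}. If $r^2u$ is bounded on bounded sets, then $u$ is a constant multiple of $r^{-2}$.
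\end{prop}

\begin{prop}[{\cite[Section 6, and Theorem 1.7 with its proof]{CMSb}}]\label{A:family}
Every $C^\infty$ neighborhood of $\Gamma$ contains a smooth family $(\Gamma_s)_{|s|\leqslant s_0}$ whose minimizing currents have the following properties.
\begin{enumerate}[(a)]
\item They have multiplicity one, are smooth up to the boundary near it, and form a compact family. Those with different values of $s$ have disjoint supports.
\item Near the boundary they are graphs, with uniform $C^1$ bounds, over a fixed hypersurface with boundary. Along the boundary the heights increase in $s$ at a rate bounded below by a positive constant.
\item There is $r_0>0$ such that each of them is a minimizing boundary in $B_{r_0}(p)$ whenever $p$ is a singular point of any of them.
\end{enumerate}
\end{prop}

\end{document}
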